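\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathrm O_d(\R)}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}
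\DeclareMathOperator{\tr}{tr}

\title{Non-Gaussian Reflection Positive Measures in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\ge2$, and in particular for $d=4$, we construct a probability
measure on $\cS'(\R^d)$ which is euclidean invariant, reflection positive and mixing,
has exponential moments, and whose Wightman field is not a generalized free field.
The field is the Wick square of the free field, which for $d\ge4$ is not a random
distribution over the gaussian measure. This follows from a general theorem: after a
change of contact terms, every invariant, reflection positive and summable sequence
of cumulants belongs to a reflection positive probability measure. We also
characterize the scalar Wightman theories which are realized by bounded local
observables of such a measure. They include all Wick polynomials of the massive
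free field.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The euclidean approach to quantum field theory starts from a probability measure on
the space $\cS'(\R^d)$ of tempered distributions. If it is invariant under the
euclidean motion group, reflection positive and mixing, and if its moments do not
grow too fast, then the theorem of Osterwalder and Schrader \cite{OS73,OS75} turns
it into a Wightman field. Two questions are as old as this approach. Is there, for
$d\ge4$, any such measure whose Wightman field is not a generalized free field? And
which Wightman theories come from reflection positive probability measures?

For $d=2,3$ the first question is answered by the models of constructive field theory
\cite{GJ87}. For $d\ge4$, the scaling limits of the Ising and $\varphi^4$ lattice
models are gaussian \cite{Ai82,Fr82,AD21}. Mixing gaussian measures destroys
ergodicity, and adding a Poisson noise to a gaussian field changes its cumulants only
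at coinciding points. Convolutions of non-gaussian L\'evy noise lead to fields with
indefinite metric \cite{AGW96,AG15}. The measures of Tlas \cite{Tl21} live on a
compactification of the space of distributions. We know of no earlier example for
$d\ge4$. On the relativistic side the Wick square of the free field is an obvious
candidate. But its euclidean two-point function behaves like $|x|^{4-2d}$, which is
not locally integrable for $d\ge4$.

Concerning the second question, Borchers and Yngvason showed that distributions are
the moments of a positive measure exactly when they are positive on positive
polynomials \cite{BY75}, and they studied representations of Schwinger functions by
complex measures \cite{BY76}. This leaves open whether a positive measure exists for
a given theory and whether it is reflection positive. The reconstruction theorems of
Klein and Landau \cite{Kl78,KL75} do produce reflection positive measures. Jorgensen,
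Neeb and \'Olafsson \cite{JNO16} extended them to symmetric Lie groups with a total
subsemigroup. The half-space semigroup of the motion group is not total, and the
construction in \cite[Section~5]{JNO16} which does not need totality is gaussian.

In this article we answer the first question affirmatively
(Theorem~\ref{thm:main}) and give two general answers to the second
(Theorems~\ref{thm:measure} and~\ref{thm:real}). The idea is the following. Multiplying
a characteristic functional by the exponential of a local functional affects neither
reflection positivity nor the Schwinger functions at distinct points, but it can
create positive definiteness. For this the local functional has to involve
derivatives of high order.

Section~\ref{sec:2} fixes the terminology. In Section~\ref{sec:3} we construct a
L\'evy noise, of the type considered by Gelfand and Vilenkin \cite{GV64}, whose
logarithmic derivative along every distribution of a given order in a given cube is
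a \emph{bounded} function (Proposition~\ref{prop:noise}). Everything else rests on this
estimate.

In Section~\ref{sec:4} we use this noise to absorb an arbitrary summable sequence of
cumulants, without any positivity assumption (Theorem~\ref{thm:absorb}). If the
sequence is invariant and reflection positive, we obtain a measure satisfying all
Osterwalder--Schrader axioms (Theorem~\ref{thm:measure}). Thus, for this class,
Nelson--Symanzik positivity is only a matter of contact terms.

Section~\ref{sec:5} contains the existence theorem (Theorem~\ref{thm:main}). Besides
the Wick square it covers the scalar bilinear of the free Dirac field, for which there
is no underlying probability measure to begin with.

In Section~\ref{sec:6} we drop all assumptions on short distances. We show that a
scalar Wightman field with real Schwinger functions is, after smearing, realized by a
bounded local observable of an invariant reflection positive measure if and only if
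it satisfies a positivity condition at low density (Theorem~\ref{thm:real}). Positivity
at low density plays a similar role in the realizability problem for point processes
\cite{KLS07}. An appendix contains the polymer estimates we need.

We stress that our examples for $d\ge4$ are Wick polynomials of free fields, so they
describe no scattering. We also claim neither the Markov property nor the stronger
growth axioms of \cite[Section~6.1]{GJ87}, which require an entire characteristic
functional.

\section{Reflection positive measures}\label{sec:2}

Throughout, $d\ge2$, $G=\R^d\rtimes\OO$, $\theta(x_0,\mathbf x)=(-x_0,\mathbf x)$ and
$\R^d_+=\{x_0>0\}$. We write $\cD\subseteq\cS$ for the real test function spaces and
$\Phi(f)$ for evaluation in $f$ on $\cS'$. For a probability measure $\mu$ on $\cS'$ we
put $\hat\mu(f)=\int e^{i\Phi(f)}d\mu$ and $\cE=L^2(\mu)$. The subspace $\cE_+$ consists
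of the functions measurable with respect to the $\Phi(f)$, $f\in\cD(\R^d_+)$.

\begin{Definition}
We call $\mu$ a \emph{euclidean measure} if it is $G$-invariant and
$\la\theta F,F\ra\ge0$ for all $F\in\cE_+$. As in \cite{JNO16}, we then write
$q\colon\cE_+\to\widehat\cE$ for the canonical map to the Hilbert space defined by this
form. Time translations induce a semigroup $e^{-tH}$ on $\widehat\cE$.
\end{Definition}

Since exponentials are total in $\cE_+$, reflection positivity means that the kernel
$\hat\mu(f-\theta h)$ on $\cD(\R^d_+)$ is positive definite. We use two classical
results. By Minlos' theorem \cite{GV64}, a positive definite function $Z$ on $\cD$ with
$Z(0)=1$ which is continuous in $0$ for the topology of $\cS$ is the Fourier transform
of a unique probability measure on $\cS'$. By \cite{OS75}, if a euclidean measure is
mixing under translations and
\begin{gather}\label{eq:OS}
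\int|\Phi(f_1)\cdots\Phi(f_n)|\,d\mu\le C\,n!\,|f_1|_*\cdots|f_n|_*
\end{gather}
for a continuous norm $|\cdot|_*$ on $\cS$, then its moments at distinct points are the
Schwinger functions of a unique Wightman theory.

\begin{Definition}
For hermitian functions $F,F'$ on a real vector space we write $F\preceq F'$ if both
$F'+F$ and $F'-F$ are positive definite. Equivalently, $|\la F\ra|\le\la F'\ra$ for every
functional of the form
\begin{gather}\label{eq:bracket}
\la F\ra=\sum_{j,l}c_j\overline{c_l}\,F(f_j-f_l).
\end{gather}
\end{Definition}

This relation is transitive. It is preserved by integration against positive measures,
by linear substitutions and by multiplication with positive definite functions. For
real integrable functions on a finite-dimensional space, $|u|\le w$ implies
$\hat u\preceq\hat w$.

The $k$-jet $j^kf=(f,\nabla f,\dots,\nabla^kf)$ takes values in the euclidean space
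$J_k=\bigoplus_{j\le k}(\R^d)^{\otimes j}$, on which $\OO$ acts isometrically. For a cube or
ball $A$ we put $\|f\|_{C^k(A)}=\sup_A|j^kf|$, and $C^k(A)^*$ is the space of real
functionals bounded in this norm. We recall the Sobolev inequality
\begin{gather}\label{eq:sob}
\sup_A|f|\le C_A\int_A|j^df|.
\end{gather}
For a function $\psi$ on $J_K$ we abbreviate $\psi[f](x)=\psi(j^Kf(x))$. For $\nu\in\Z^d$
we put $\la\nu\ra=1+|\nu|$. The letters $c,C$ denote positive constants which may change
from line to line.

\section{L\'evy noises with bounded logarithmic derivatives}\label{sec:3}

In this section we construct noises whose distribution changes by a bounded factor
under a shift. We call a continuous, even, $\OO$-invariant function $\psi$ on some $J_K$
a \emph{noise exponent} if $0\le\psi(\xi)\le C|\xi|^2$ and $e^{-t\psi}$ is positive definite
for all $t>0$. Then $f\mapsto\exp(-\int w\,\psi[f])$ is positive definite on $\cD$ for every
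bounded measurable $w\ge0$. For a closed cube $Q$ with side length $>2$, let $Q'$ be the
concentric cube whose sides are shorter by~$2$.

\begin{Proposition}\label{prop:noise}
Let $k\in\N$ and $K=k+2d$, and let $p(a)=ce^{-|a|}$ be normalized as a probability density
on $J_K$. Consider the noise exponent and the functional
\begin{gather*}
\psi_k[f]=|j^{K+d}f|^2+1-\hat p(j^Kf),\qquad N_Q(f)=\exp\Big(-\int_Q\psi_k[f]\Big).
\end{gather*}
There is a constant $C$, depending only on $d$, $k$ and the size of $Q$, such that
\begin{gather*}
iv\,N_Q\preceq C\|v\|\,N_Q\qquad\text{for all}\quad v\in C^k(Q')^*.
\end{gather*}
\end{Proposition}

\begin{proof}
For a finite set $X\subseteq Q$ put
\begin{gather*}
M_X(f)=\exp\Big(-\int_Q|j^{K+d}f|^2\Big)\prod_{y\in X}\hat p(j^Kf(y)).
\end{gather*}
Then $N_Q=\E M_\Pi$ for a Poisson process $\Pi$ of intensity one on $Q$. Fix a functional
\eqref{eq:bracket} and consider the smooth real function
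$h_X(y)=\la if(y)M_X(f)\ra$. We claim that
\begin{gather}\label{eq:two}
|j^Kh_X(y)|\le\la M_X\ra\quad(y\in X),\qquad
|j^Kh_X(y)|\le C\la M_{X\cup\{y\}}\ra\quad(y\in Q\setminus X).
\end{gather}
Let $a\in J_K$ be a unit vector. From $|\partial_ap|\le p$ we get
$i(a\cdot\xi)\hat p(\xi)\preceq\hat p(\xi)$, which gives the first inequality. By
\eqref{eq:sob} there is a $c>0$ for which $\int_Q|j^{K+d}f|^2-c|j^Kf(y)|^2$ is a
non-negative quadratic form for every $y\in Q$. Hence $M_X$ is the product of
$e^{-c|j^Kf(y)|^2}$ and a positive definite function. Let $\gamma$ be the gaussian density
on $J_K$ with $\hat\gamma(\xi)=e^{-c|\xi|^2}$. Since $p*\gamma$ is bounded below by a multiple
of $p$, we have $|\partial_a\gamma|\le C\,p*\gamma$, so that
$i(a\cdot\xi)\hat\gamma\preceq C\hat p\hat\gamma$. This gives the second inequality.

Next let $h$ be smooth and $r=|x-y|\le1$. Rescaling \eqref{eq:sob} gives
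$r^d\sup_{B(x,r)}|u|\le C\int_{B(x,r)}|j^du|$. Together with Taylor's formula at $y$ with
remainder of order $d$, this yields
\begin{gather}\label{eq:taylor}
|j^kh(x)|\le C|j^Kh(y)|+C\int_{B(x,r)}|j^Kh|.
\end{gather}
Fix $x\in Q'$. If $\dist(x,X)\le1$, we apply \eqref{eq:taylor} to $h_X$ and a point $y\in X$
nearest to $x$. Otherwise we apply \eqref{eq:sob} on $B(x,1)$. In both cases
\eqref{eq:two} leads to
\begin{gather*}
|j^kh_X(x)|\le C\la M_X\ra
+C\int_Q\mathbf 1\{|y-x|<\dist(x,X)\}\,\la M_{X\cup\{y\}}\ra\,dy.
\end{gather*}
Put $X=\Pi$. By the Mecke formula
$\E\int u(y,\Pi)\,dy=\E\sum_{y\in\Pi}u(y,\Pi\setminus\{y\})$ \cite[Chapter~4]{LP18}, the
expectation of the last integral equals
\begin{gather*}
\E\Big(\la M_\Pi\ra\sum_{y\in\Pi}\mathbf 1\{|y-x|<\dist(x,\Pi\setminus\{y\})\}\Big).
\end{gather*}
At most one point of $\Pi$ is closer to $x$ than all the others, so this is at most
$\la N_Q\ra$. Therefore $h(y)=\la if(y)N_Q(f)\ra=\E h_\Pi(y)$ satisfies
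$\|h\|_{C^k(Q')}\le C\la N_Q\ra$. As $\la ivN_Q\ra=v(h)$, the assertion follows.
\end{proof}

\begin{Corollary}\label{cor:noise}
For $v\in C^k(Q')^*$ the following assertions hold:
\begin{itemize}\itemsep=0pt
\item[\rm(i)] If $C\|v\|\le1$, then $(1+v^2)N_Q^2$ is positive definite.
\item[\rm(ii)] $e^{iv}N_Q\preceq e^{C\|v\|}N_Q$.
\end{itemize}
\end{Corollary}

\begin{proof}
(i) This function is the product of $(1+iv)N_Q$ and $(1-iv)N_Q$.

(ii) The function $u(t)=\la e^{itv}N_Q\ra$ is non-negative and satisfies
$|u'|\le C\|v\|u$.
\end{proof}

In Section~\ref{sec:6} we need a subexponential bound in (ii). It is obtained by adding
jumps with heavier tails.

\begin{Proposition}\label{prop:heavy}
For every $k\in\N$ there is a noise exponent $\widetilde\psi$ such that
$\widetilde N_Q(f)=\exp(-\int_Q\widetilde\psi[f])$ satisfies
\begin{gather*}
e^{iv}\widetilde N_Q\preceq\exp\big(C(1+\|v\|)^{1/2}\big)\widetilde N_Q
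\qquad\text{for all}\quad v\in C^k(Q')^*.
\end{gather*}
\end{Proposition}

\begin{proof}
Let $l=k+4d$, let $p_1(a)=c\exp(-|a|^{1/4})$ be normalized on $J_l$, and put
$\widetilde\psi[f]=\psi_l[f]+1-\hat p_1(j^lf)$. We write $N$ for the functional $N_Q$ belonging
to $\psi_l$, and $L$ for any bound of the form $\exp(C(1+\|v\|)^{1/4})$.

Divide $Q'$ into $n^d$ congruent cubes $Q_i$, where
$n=\lceil(1+\|v\|)^{1/(4d)}\rceil$. By the Hahn--Banach theorem, $v(f)$ is the integral of
$j^kf$ against a vector measure. Hence $v=\sum v_i$ with $v_i\in C^k(Q_i)^*$ and
$\|v_i\|\le\|v\|$. For $y\in Q_i$, choose $a_y\in J_l$ with $|a_y|\le C\|v\|$ such that
$a_y\cdot j^lf(y)$ is the value of $v_i$ on the Taylor polynomial of $f$ at $y$ of degree
$l-1$. If $|a-a_y|\le1$, then $v_i(f)-a\cdot j^lf(y)$ has norm at most
$C\|v\|n^{-4d}+1\le C$ in $C^l(Q')^*$. We apply Corollary~\ref{cor:noise}(ii) to this
functional, multiply by $e^{ia\cdot j^lf(y)}$ and average over $a$. This gives
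\begin{gather*}
e^{iv_i}N\preceq C\,\hat w_y(j^lf(y))\,N,
\end{gather*}
where $w_y$ is the uniform density on the unit ball around $a_y$. Subadditivity of
$|a|^{1/4}$ implies $w_y\le Lp_1$ and $w_y*p_1\le Lp_1$. Hence both $e^{iv_i}N$ and
$e^{iv_i}\hat p_1(j^lf(y))N$ are $\preceq L\,\hat p_1(j^lf(y))N$. With
$u_i(f)=\int_{Q_i}\hat p_1(j^lf)$, integration over $y$ yields
\begin{gather*}
|Q_i|\,e^{iv_i}N\preceq Lu_iN,\qquad e^{iv_i}u_iN\preceq Lu_iN.
\end{gather*}
Since $u_i$ is positive definite and $|Q_i|^{-1}\le L$, the exponential series gives
$e^{iv_i}e^{u_i}N\preceq Le^{u_i}N$. As $\widetilde N_Q$ is the product of $e^{u_i}N$ and a
positive definite function, $e^{iv_i}\widetilde N_Q\preceq L\widetilde N_Q$. Using this for each
$i$ in turn, we arrive at $e^{iv}\widetilde N_Q\preceq L^{n^d}\widetilde N_Q$, which is the
assertion.
\end{proof}

\section{From reflection positive cumulants to measures}\label{sec:4}

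In this section we show that contact terms can turn a formal generating functional into
a characteristic functional. For $z\in\Z^d$ let $\Delta_z=z+[0,1)^d$.

\begin{Definition}\label{def:sum}
A sequence $T=(T_n)_{n\ge1}$ of real symmetric distributions on $(\R^d)^n$ is called
\emph{summable} if there are $k\ge1$, $C_0>0$ and real measures $m_{n,\alpha}$, where
$\alpha\in\N_0^{dn}$ and $|\alpha|\le k$, such that, for all $n$ and $z$,
\begin{gather*}
T_n(F)=\sum_\alpha\int\partial^\alpha F\,dm_{n,\alpha},\qquad
\sum_\alpha|m_{n,\alpha}|\big(\{x\colon x_i\in\Delta_z\text{ for some }i\}\big)\le C_0^n\,n!.
\end{gather*}
Then $W(g)=\sum_nT_n(g^{\otimes n})/n!$ converges for $g\in\cD_\C$ with
$\|g\|_\infty<1/C_0$. We call $T$ \emph{reflection positive} if, for some $\eps_0>0$, the
kernel $e^{W(g+\theta\bar h)}$ is positive definite on
$\{g\in\cD_\C(\R^d_+)\colon\|g\|_\infty<\eps_0\}$.
\end{Definition}

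The last condition is the generating function form of reflection positivity for the
moments whose cumulants are the $T_n$.

\subsection{The absorption theorem}

\begin{Theorem}[Absorption Theorem]\label{thm:absorb}
Let $T$ be summable. There is a continuous, even, $\OO$-invariant function $\psi$ on some
$J_K$, analytic near $0$ with $\psi(0)=0$, such that
\begin{gather}\label{eq:Z}
Z(f)=\exp\Big(W\big(\eps(e^{if}-1)\big)-\int_{\R^d}\psi[f]\Big)
\end{gather}
is positive definite on $\cD$ for every sufficiently small $\eps>0$.
\end{Theorem}

The proof uses the following one-dimensional fact.

\begin{Lemma}\label{lem:strip}
Let $0<2a\le b$ and $u\in\R$. There is a complex measure $\lambda$ on the strip
$|\operatorname{Im}\xi|\le b$, at total variation distance at most $2a/b$ from $\delta_{ia}$ or
from $\delta_{-ia}$, such that
\begin{gather*}
\frac1{2\pi}\int_\R\frac{F(\xi)e^{-iu\xi}}{1+\xi^2/a^2}\,d\xi
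=\frac a2\,e^{-a|u|}\int F\,d\lambda
\end{gather*}
for all bounded continuous $F$ on the strip which are holomorphic in its interior.
\end{Lemma}

\begin{proof}
By symmetry we may assume $u\ge0$. Move the contour to $\R-ib$. The pole at $-ia$
contributes $\frac a2e^{-au}F(-ia)$. After division by $\frac a2e^{-au}$, the remaining integral
is given by a measure of total variation at most
$\frac a\pi\int_\R(t^2+(b-a)^2)^{-1}dt=a/(b-a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
\emph{Step 1. Coordinates.}
Let $(e_\nu)_{\nu\in\Z^d}$ be the real trigonometric orthonormal basis of $L^2([-1,2]^d)$, and let
$\chi\in\cD((-1,2)^d)$ equal $1$ on $[0,1]^d$. Put
$\ell_{z\nu}(f)=\int\chi(x)f(z+x)e_\nu(x)\,dx$. Then
\begin{gather}\label{eq:fourier}
f(z+\cdot)=\sum_\nu\ell_{z\nu}(f)e_\nu\ \text{ in }C^\infty([0,1]^d),\qquad
|\ell_{z\nu}(f)|\le C_l\la\nu\ra^{-l}\|f\|_{C^l(z+[-1,2]^d)}
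\end{gather}
for all $l$. With $k$ as in Definition~\ref{def:sum}, we set
\begin{gather*}
b_\nu=b\la\nu\ra^{-k-2d-1},\qquad a_\nu=\delta\,b_\nu\la\nu\ra^{-d-1}.
\end{gather*}
Here $b>0$ is so small that $\sum b_\nu\|e_\nu\|_{C^{k+d}}\le1$, and $\delta\le1/2$ is fixed in
Step~3.

Let $\Lambda,I\subseteq\Z^d$ be finite, and consider the tube of all $\xi\in\C^{\Lambda\times I}$ with
$|\operatorname{Im}\xi_{z\nu}|\le b_\nu$. Define $f_\xi(z+x)=\sum_{\nu\in I}\xi_{z\nu}e_\nu(x)$ for
$z\in\Lambda$ and $x\in[0,1)^d$, and $f_\xi=0$ on all other cubes. Derivatives of $f_\xi$ are taken
separately on each cube, so that $|\operatorname{Im}j^{k+d}f_\xi|\le1$. No constant below depends
on $\Lambda$ or $I$.

\emph{Step 2. Bounds on the tube.}
Using the complex bilinear scalar product, we put
\begin{gather*}
D_z=\int_{\Delta_z}\big(j^{k+d}f_\xi\cdot j^{k+d}f_\xi\big)^k,\qquad
U_z=\big(1+\|f_\xi\|_{C^k(\Delta_z)}\big)^k.
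\end{gather*}
For $|\operatorname{Im}\zeta|\le1$ we have
$\operatorname{Re}(\zeta\cdot\zeta)^k\ge\frac12|\zeta|^{2k}-C$. Hence \eqref{eq:sob} gives
$\operatorname{Re}D_z\ge cU_z^2-C$, and there is an $A_0\ge1$, independent of $\delta$, with
\begin{gather}\label{eq:damp}
\big|e^{U_z-D_z}\big|\le A_0.
\end{gather}
Let $g_\xi=\eps(e^{if_\xi}-1)$. For $\varnothing\ne X\subseteq\Lambda$, let $E_{n,X}$ be the set of
$n$-tuples for which the cubes $\Delta_z$ containing an entry are exactly those with $z\in X$. Put
\begin{gather*}
W_X(\xi)=\sum_{n\ge|X|}\frac1{n!}\sum_\alpha
\int_{E_{n,X}}\partial^\alpha g_\xi^{\otimes n}\,dm_{n,\alpha}.
\end{gather*}
On $\Delta_z$ we have $|\partial^\beta g_\xi|\le C_1\eps\,U_z^{|\beta|/k}$ for $|\beta|\le k$. Since
$|\alpha|\le k$, it follows that
\begin{gather}\label{eq:WX}
|W_X|\le w_X\sum_{z\in X}U_z,\qquad\text{where}\quad
w_X=\sum_{n\ge|X|}\frac{(C_1\eps)^n}{n!}\sum_\alpha|m_{n,\alpha}|(E_{n,X}).
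\end{gather}
Let $A=4A_0$ and $B=24A^2$. If $BC_0C_1\eps\le1/2$, then, for every $y$,
\begin{gather}\label{eq:wsum}
\sum_{X\ni y}B^{|X|}w_X\le\sum_{n\ge1}(BC_0C_1\eps)^n\le1.
\end{gather}
In particular $\sum_X|W_X|\le\sum_zU_z$. By \eqref{eq:damp}, the function
\begin{gather*}
F(\xi)=\exp\Big(\sum_{X\subseteq\Lambda}W_X-\sum_{z\in\Lambda}D_z\Big)
\end{gather*}
is bounded and continuous on the tube. It is holomorphic in each variable inside its strip,
and $F(-\xi)=\overline{F(\xi)}$ for real $\xi$.

\emph{Step 3. The function $F_1(\xi)=F(\xi)\prod_{z,\nu}(1+\xi_{z\nu}^2/a_\nu^2)^{-1}$ is positive
definite on $\R^{\Lambda\times I}$.}
It is integrable and hermitian, so its inverse Fourier transform $\check F_1$ is continuous
and real. Fix $u$ and apply Lemma~\ref{lem:strip} in each variable. We find that
$\check F_1(u)$ is a positive multiple of $\int F\,d\bigotimes_z\lambda^0_z$, where $\lambda_z^0$ is a
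complex measure in the variables $(\xi_{z\nu})_{\nu\in I}$ with
\begin{gather*}
\|\lambda_z^0-\delta_{\xi^0}\|\le\prod_\nu(1+2a_\nu/b_\nu)-1\le e^{C\delta}-1,
\qquad\xi^0_\nu=\pm ia_\nu.
\end{gather*}
We have $|D_z(\xi^0)|\le\delta^{2k}$ and $|e^{-D_z}|\le A_0$. We can therefore fix $\delta$,
independently of $u$, such that $\|\lambda_z^0\|\le2$ and $c_z=\int e^{-D_z}d\lambda_z^0$ satisfies
$|c_z|\ge1/2$. The measures $\lambda_z=c_z^{-1}e^{-D_z}\lambda_z^0$ have total mass one, and
$\int e^{U_z}d|\lambda_z|\le A$ by \eqref{eq:damp}. In view of \eqref{eq:WX} and \eqref{eq:wsum},
Lemma~\ref{lem:high} shows that
\begin{gather*}
\int F\,d\bigotimes_z\lambda_z^0
=\prod_zc_z\int\exp\Big(\sum_XW_X\Big)\,d\bigotimes_z\lambda_z\ne0.
\end{gather*}
Thus $\check F_1$ has no zero and hence a constant sign. So $F_1$ or $-F_1$ is positive
definite, and $F_1(0)=1$ excludes the second case.

\emph{Step 4. Removing the denominators.}
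We apply Proposition~\ref{prop:noise} with $l=k+4d+2$ in place of $k$ and with $Q=[-2,3]^d$.
Let $s_\nu=s\la\nu\ra^{-d}$, so that $a_\nu s_\nu=\delta bs\la\nu\ra^{-l}$. By \eqref{eq:fourier}, the
functionals $\ell_{z\nu}/(a_\nu s_\nu)$ have norm at most $C/s$ in $C^l(Q'+z)^*$. For large $s$,
Corollary~\ref{cor:noise}(i), evaluated in $s_\nu f$, shows that all functions
\begin{gather*}
\big(1+\ell_{z\nu}(f)^2/a_\nu^2\big)N_{Q+z}(s_\nu f)^2
\end{gather*}
are positive definite. Multiplying them with $F_1((\ell_{z\nu}(f)))$, we see that
\begin{gather*}
F\big((\ell_{z\nu}(f))\big)\prod_{z\in\Lambda,\,\nu\in I}N_{Q+z}(s_\nu f)^2
\end{gather*}
is positive definite on $\cD$. Let first $I$ and then $\Lambda$ increase to $\Z^d$. By
\eqref{eq:fourier}, these functions converge pointwise to \eqref{eq:Z} with
\begin{gather*}
\psi[f]=|j^{k+d}f|^{2k}+2\cdot5^d\sum_\nu\psi_l[s_\nu f].
\end{gather*}
The function $\psi_l$ is analytic near $0$ because $p$ has exponential tails, it vanishes there
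to second order, and $\sum s_\nu^2<\infty$. Hence $\psi$ has the stated properties.
\end{proof}

\subsection{The Osterwalder--Schrader axioms}

\begin{Theorem}\label{thm:measure}
Let $T$ be summable, $G$-invariant and reflection positive. Then there is a euclidean
measure $\mu$ with the following properties:
\begin{itemize}\itemsep=0pt
\item[\rm(i)] For some continuous norm $|\cdot|_*$ on $\cS$ we have
$\int e^{|\Phi(f)|}d\mu\le C$ whenever $|f|_*\le1$. In particular, \eqref{eq:OS} holds.
\item[\rm(ii)] The $n$-th cumulant of $\mu$ coincides with $T_n$ at pairwise distinct points.
\item[\rm(iii)] $\mu$ is mixing under translations.
\end{itemize}
\end{Theorem}

\begin{proof}
Take $Z$ from Theorem~\ref{thm:absorb} with $2\eps<\min(\eps_0,1/C_0)$, and put
$g_f=\eps(e^{if}-1)$. Formula \eqref{eq:Z} defines a bounded holomorphic function on a small
ball in $\cS_\C$ for the norm $\sum_z\|f\|_{C^K(\Delta_z)}$. By Minlos' theorem there is a
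probability measure with $\hat\mu(f)=Z(f/\eps)$, and it is $G$-invariant because $Z$ is.

For $f,h\in\cD(\R_+^d)$ the supports of $f$ and $\theta h$ are disjoint. Therefore
\begin{gather}\label{eq:RP}
Z(f-\theta h)=e^{-\int\psi[f]}\,e^{-\int\psi[h]}\,e^{W(g_f+\theta\overline{g_h})},
\end{gather}
and this kernel is positive definite because $\|g_f\|_\infty<\eps_0$. So $\mu$ is a euclidean measure.

(i) If the characteristic function of a random variable is analytic in a disc, then its values on
the imaginary axis in that disc are the exponential moments. This bounds
$\int e^{\pm\Phi(f)}d\mu$ for $f$ in a small ball. Now \eqref{eq:OS} follows from H\"older's inequality.

(ii) If $f_1,\dots,f_n$ have disjoint supports and $f=\sum t_jf_j$, then $g_f=\sum g_{t_jf_j}$ and
$\psi[f]=\sum\psi[t_jf_j]$. As $\psi$ is even, we get
$\partial_{t_1}\cdots\partial_{t_n}\log\hat\mu(f)|_{t=0}=i^nT_n(f_1\otimes\dots\otimes f_n)$.

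(iii) Let $f,h\in\cD$ and let $h_x$ be the translate of $h$ by $x$. For large $|x|$, the quotient
$Z(f+h_x)/(Z(f)Z(h_x))$ is the exponential of $W(g_f+g_{h_x})-W(g_f)-W(g_{h_x})$. The $n$-th term
of this difference involves only tuples with one entry in $\supp f$ and one in $\supp h_x$. It
tends to $0$ as $|x|\to\infty$ and is bounded by $C(2\eps C_0)^n$. So the quotient tends to $1$.
Since exponentials are total in $\cE$, the measure is mixing.
\end{proof}

\section{Non-gaussian euclidean measures}\label{sec:5}

We now apply Theorem~\ref{thm:measure} to quadratic expressions in free fields of mass $m>0$.

\begin{Theorem}[Existence Theorem]\label{thm:main}
For every $d\ge2$ there is a probability measure $\mu$ on $\cS'(\R^d)$ which is invariant under
the euclidean motion group, reflection positive and mixing, has the exponential moments of
Theorem~{\rm\ref{thm:measure}(i)}, and whose Wightman field is the Wick square
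$\frac12{:}\varphi^2{:}$ of the free scalar field. Its truncated four-point function is strictly
positive at distinct points. The Hamiltonian on $\widehat\cE$ has a unique ground state and no
spectrum in $(0,2m)$.

For even $d$ there is also a measure with these properties, apart from the statement on the
four-point function, whose Wightman field is the scalar bilinear of the free Dirac field.
\end{Theorem}

We treat both cases together. Let $P_0$ be the Green function of $m^2-\Delta$. In the scalar case
put $P=P_0$ and $\kappa=\frac12$. In the Dirac case put $P=(m-\sum\gamma_j\partial_j)P_0$ and
$\kappa=-1$, where the $\gamma_j$ are hermitian Dirac matrices. In both cases
$\|P(x)\|\le C|x|^{1-d}e^{-m|x|/2}$. By Wick's theorem, the truncated Schwinger functions are $0$
for $n=1$ and, for $n\ge2$, the symmetrizations of $\kappa(n-1)!\,c_n$, where
\begin{gather*}
c_n(x)=\tr P(x_1-x_2)P(x_2-x_3)\cdots P(x_n-x_1).
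\end{gather*}
The functions $c_n$ are real and $G$-invariant because, for even $d$, traces of products of Dirac
matrices are real $\OO$-invariant tensors.

\begin{Lemma}\label{lem:ren}
There is a summable $G$-invariant sequence $T$ with
$W(g)=\kappa\sum_{n\ge2}\frac1n\widetilde c_n(g^{\otimes n})$, where $\widetilde c_n(F)=\int c_nF$ whenever
$F$ vanishes near the diagonal $\{x_1=\dots=x_n\}$.
\end{Lemma}

\begin{proof}
The function $\|P(\cdot)\|$ lies in $L^1\cap L^{(d+1)/d}$. By Young's inequality its $(d+1)$-fold
convolution is bounded. Hence $\int|c_n|\,dx_2\cdots dx_n\le C^n$ for $n>d$, and for these $n$ we put
$\widetilde c_n=c_n$.

For $2\le n\le d$ we use the usual Taylor subtraction (cf.~\cite{EG73}). Let $\bar x$ be the
orthogonal projection of $x$ to the diagonal and $r=|x-\bar x|$. At least one of the factors of $c_n$
has an argument of length $\ge cr$, and $\|P(y)\|\min(1,|y|)^d$ is bounded. The other $n-1$ factors
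are integrable, so $\int|c_n|\min(1,r)^d\,dx_2\cdots dx_n<\infty$. We put
\begin{gather*}
\widetilde c_n(F)=\int c_n(x)\Big(F(x)-\mathbf 1\{r\le1\}
\sum_{|\alpha|<d}\frac{(x-\bar x)^\alpha}{\alpha!}\partial^\alpha F(\bar x)\Big)dx.
\end{gather*}
This distribution is real and $G$-invariant. The integral form of the Taylor remainder represents it
as in Definition~\ref{def:sum} with $k=d$. Now let $T_1=0$ and let $T_n$ be the symmetrization of
$\kappa(n-1)!\,\widetilde c_n$.
\end{proof}

\begin{Lemma}\label{lem:rp}
The sequence $T$ is reflection positive.
\end{Lemma}

\begin{proof}
Let $g,h\in\cD_\C(\R^d_+)$ have small sup-norm. The kernel $t_g$ of the operator
$\sum_{j\ge0}g(Pg)^j$ is a finite matrix-valued measure on $\supp g\times\supp g$. We expand
$(g+\theta\bar h)^{\otimes n}$ into words in the two letters $g$ and $\theta\bar h$. On words containing
both letters $\widetilde c_n=c_n$, and the resulting series of integrals converges absolutely. We group
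these words by the number $j$ of maximal cyclic runs of $g$. A word of length $n$ with a marked run is
the same as a sequence of $2j$ run lengths together with one of $n$ starting positions. Hence
\begin{gather}\label{eq:cross}
W(g+\theta\bar h)-W(g)-\overline{W(h)}
=\kappa\sum_{j\ge1}\frac1j\operatorname{Tr}\big(t_gP\,t_{\theta\bar h}P\big)^j.
\end{gather}

For $x,y\in\R^d_+$ there are factorizations
\begin{gather}\label{eq:fact}
P(x-\theta y)\gamma_0=a(x)^*a(y),\qquad\gamma_0P(\theta y-x)=\pm b(y)^*b(x),
\end{gather}
where $a(x)$ and $b(x)$ map into an $L^2$-space over $\R^{d-1}$. The upper sign and $\gamma_0=1$
belong to the scalar case. Indeed, let $\omega=(m^2+\mathbf p^2)^{1/2}$. In the scalar case the partial
Fourier transform of $P_0$ gives
\begin{gather*}
a(x)(\mathbf p)=b(x)(\mathbf p)
=\big(2\omega(2\pi)^{d-1}\big)^{-1/2}e^{-\omega x_0-i\mathbf p\cdot\mathbf x}.
\end{gather*}
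In the Dirac case this function is multiplied by the square root of
$\omega+m\gamma_0-i(\boldsymbol\gamma\cdot\mathbf p)\gamma_0$ for $a$, and of
$\omega-m\gamma_0-i\gamma_0(\boldsymbol\gamma\cdot\mathbf p)$ for $b$. Both matrices are non-negative, since
they differ from $\omega$ by a hermitian matrix with square $\omega^2$.

The identity $P(\theta y-\theta x)=\gamma_0P(x-y)^*\gamma_0$ implies
$t_{\theta\bar h}(\theta y',\theta y)=\gamma_0t_h(y,y')^*\gamma_0$. Define the trace class operator
$A_g=\int b(x)\,t_g(dx,dx')\,a(x')^*$. By \eqref{eq:fact}, the $j$-th trace in \eqref{eq:cross} equals
$(\pm1)^j\operatorname{Tr}(A_gA_h^*)^j$. For $h=g$, absolute convergence of \eqref{eq:cross} forces
$\|A_g\|<1$. We conclude that
\begin{gather}\label{eq:det}
e^{W(g+\theta\bar h)}=e^{W(g)}\,\overline{e^{W(h)}}\,\det(1\mp A_gA_h^*)^{-\kappa}.
\end{gather}
In the Dirac case, $\det(1+A_gA_h^*)=\sum_j\operatorname{Tr}(\wedge^jA_g)(\wedge^jA_h)^*$ is a positive
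definite kernel. In the scalar case the vectors $a(x)$ lie in a real form of the Hilbert space and $t_g$
is symmetric, so $A_g$ is a complex symmetric operator. For symmetric Hilbert--Schmidt operators $A,A'$
of norm $<1$, the number $\det(1-AA'^*)^{-1/2}$ is the scalar product of the corresponding gaussian
vectors in the symmetric Fock space \cite[Section~5]{Se81}. So \eqref{eq:det} is positive definite in
this case as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:ren} and~\ref{lem:rp}, Theorem~\ref{thm:measure} applies. Its part (ii) identifies
the Wightman field, and $c_4>0$ in the scalar case.

Translating $g$ by $t>0$ in time replaces $A_g$ by $e^{-t\omega}A_ge^{-t\omega}$. Thus \eqref{eq:RP} and
\eqref{eq:det} show that the vectors $\xi=q(e^{i\Phi(f)})$ and $\Omega=q(1)$ satisfy
$\la e^{-tH}\xi,\xi\ra-|\la\xi,\Omega\ra|^2=O(e^{-2mt})$. These vectors $\xi$ are total in $\widehat\cE$, so
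$H\ge2m$ on $\Omega^\perp$.
\end{proof}

\section{Euclidean realizations of Wightman theories}\label{sec:6}

Summability restricts the singularities at coinciding points. In this section we use only well
separated points, and we represent the field by a bounded function of $\Phi$.

Consider a hermitian scalar Wightman field with Hilbert space $\cH$ and real Schwinger functions. We
regard these as one function $S$ on the finite subsets of $\R^d$, with $S(\varnothing)=1$. By \cite{OS73},
$S$ is real analytic and $G$-invariant, and there is a total family of vectors $\Psi(X)\in\cH$,
$X\subseteq\R^d_+$, with $\la\Psi(X),\Psi(Y)\ra=S(X\cup\theta Y)$. Time translations of $X$ act on these
vectors by $e^{-tH}$.

A set is \emph{$R$-separated} if its points have mutual distances $>R$. A \emph{smearing} is a compactly
supported $\OO$-invariant probability measure $\rho$ on $\R^d$, possibly $\delta_0$. For sufficiently
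separated sets we put $S_\rho(\{x_i\})=\int S(\{x_i+y_i\})\prod_id\rho(y_i)$, and we define $\Psi_\rho$
in the same way.

\begin{Definition}
We call $S_\rho$ \emph{positive at low density} if there are $R,\eps>0$ such that
\begin{gather}\label{eq:low}
\sum_{Y\subseteq X}S_\rho(Y)\prod_{y\in Y}t_y\ge0
\end{gather}
for all finite $R$-separated sets $X$ and all $t_y\in[-\eps,\eps]$.
\end{Definition}

\begin{Theorem}[Realization Theorem]\label{thm:real}
The following are equivalent:
\begin{itemize}\itemsep=0pt
\item[\rm(a)] $S_\rho$ is positive at low density for some smearing $\rho$.
\item[\rm(b)] There are a euclidean measure $\mu$, a smearing $\rho'$ and a bounded real function $F$ of
the restriction of $\Phi$ to a ball, whose translates satisfy
$\int\prod_{x\in X}F_x\,d\mu=S_{\rho'}(X)$ for all sufficiently separated finite sets $X$.
\end{itemize}
If $S$ itself is positive at low density, then $\mu$ can be chosen such that there is a unitary map
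$\widehat\cE\to\cH$ intertwining the Hamiltonians and the spatial motions.
\end{Theorem}

The proof needs a functional which responds to a test function only if that function has no zero on a
whole ball. Such a functional cannot be analytic, which is why Proposition~\ref{prop:heavy} is needed.

\begin{Lemma}\label{lem:switch}
Let $B$ be the closed ball of radius $R$ around $0$, let $Q=[-R-1,R+1]^d$ and $k=3d+3$. There is a
continuous, even, $\OO$-invariant function $\beta\ge0$ on $C^k(B)$ such that $\beta(1)>0$,
$\beta(f)=0$ unless $|f|\ge1/2$ on all of $B$, and $\beta\widetilde N_Q\preceq\widetilde N_Q$.
\end{Lemma}

\begin{proof}
Choose a bounded linear extension operator from $C^k(B)$ to periodic $C^k$-functions. Let $\ell_\nu(f)$ be
the $\nu$-th real Fourier coefficient of the extension of $f$, multiplied by a large multiple of
$\la\nu\ra^{d+1}$. Then
\begin{gather*}
2\sup_B|f|\le\sup_\nu|\ell_\nu(f)|,\qquad\|\ell_\nu\|\le C\la\nu\ra^{-2d-2}.
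\end{gather*}
Let $\eta_\nu$ be independent random variables with density proportional to
$\prod_{j\ge1}(\sin(\tau_jx)/(\tau_jx))^2$, where $\tau_j=j^{-3/2}/6$. Counting the $j$ with
$\tau_j|x|\ge e$ shows that this density is $O(\exp(-c|x|^{2/3}))$. Its Fourier transform $\chi$ is
proportional to an infinite convolution of uniform densities. So $\chi$ is even, non-negative and
supported in $[-1,1]$. Since $\sum\|\ell_\nu\|^{1/2}<\infty$, the random functional
$v=\sum\eta_\nu\ell_\nu$ satisfies, for every $C$,
\begin{gather}\label{eq:stretch}
\E e^{C\|v\|^{1/2}}\le\prod_\nu\E e^{C\|\ell_\nu\|^{1/2}|\eta_\nu|^{1/2}}<\infty.
\end{gather}
The function $\sigma(f)=\E e^{iv(f)}=\prod_\nu\chi(\ell_\nu(f))$ is continuous, even and non-negative, and it
vanishes unless $\sup_B|f|\le1/2$. Put
\begin{gather*}
\beta(f)=c\int_{\OO}\big(\sigma(f\circ O-1)+\sigma(f\circ O+1)\big)dO
=2c\int_{\OO}\E\big(\cos v(1)\,e^{iv(f\circ O)}\big)dO.
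\end{gather*}
For small $c>0$, Proposition~\ref{prop:heavy} and \eqref{eq:stretch} give
$\beta\widetilde N_Q\preceq\widetilde N_Q$. The other properties are clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
(b) $\Rightarrow$ (a): For $\rho=\rho'$ the sum in \eqref{eq:low} equals
$\int\prod_{y\in X}(1+t_yF_y)\,d\mu$, which is non-negative if $\eps\|F\|_\infty\le1$.

(a) $\Rightarrow$ (b): We may enlarge $R$ so that $\supp\rho\subseteq B(0,R/4)$. Take $\beta$ from
Lemma~\ref{lem:switch} and put $\beta_y(f)=\beta(f(y+\cdot))$. Let $\Pi$ consist of those points of a
Poisson process of intensity one on $\R^d$ which have no other point within distance $R$. Then $\Pi$ is
$R$-separated, its law is $G$-invariant, and it has an intensity $\iota>0$. Choose $M$ such that
$\sum_{y\in X}\mathbf 1_{Q+y}\le M$ for all $R$-separated $X$. For $f\in\cD$ we put
\begin{gather*}
L(f)=M\int_{\R^d}\widetilde\psi[f],\qquad
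Z(f)=e^{-L(f)}\,\E\sum_{Y\subseteq\Pi}S_\rho(Y)\prod_{y\in Y}\eps\beta_y(f).
\end{gather*}
Only the boundedly many points of $\Pi$ in $\supp f$ contribute.

\emph{Positive definiteness.} We restrict $Z$ to test functions supported in a fixed compact set, and let
$X$ be the part of $\Pi$ in this set. We have
\begin{gather*}
\sum_{Y\subseteq X}S_\rho(Y)\prod_{y\in Y}\eps\beta_y
=2^{-|X|}\sum_{s\in\{\pm1\}^X}\Big(\sum_{Y\subseteq X}S_\rho(Y)\prod_{y\in Y}\eps s_y\Big)
\prod_{y\in X}(1+s_y\beta_y).
\end{gather*}
The coefficients on the right are non-negative by \eqref{eq:low}. The function $e^{-L}$ is the product of
$\prod_{y\in X}\widetilde N_{Q+y}$ and a positive definite function, and each
$(1\pm\beta_y)\widetilde N_{Q+y}$ is positive definite. Hence $Z$ is positive definite. It coincides with
$e^{-L}$ for $\|f\|_\infty<1/2$. So Minlos' theorem gives a $G$-invariant probability measure with
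$\hat\mu=Z$.

\emph{Reflection positivity.} Since balls are connected, $\beta_y$ is additive on test functions with
disjoint supports. For $f,h\in\cD(\R^d_+)$ we thus have
$\beta_y(f-\theta h)=\beta_y(f)+\beta_{\theta y}(h)$. The first term vanishes unless $y_0>R$, and the second
unless $y_0<-R$. The restrictions of $\Pi$ to these two half-spaces are independent. Therefore
\begin{gather*}
Z(f-\theta h)=\la V(f),V(h)\ra,\qquad\text{where}\quad
V(f)=e^{-L(f)}\,\E\sum_{Y\subseteq\Pi}\Psi_\rho(Y)\prod_{y\in Y}\eps\beta_y(f).
\end{gather*}
So $\mu$ is a euclidean measure. Moreover, $q(e^{i\Phi(f)})\mapsto V(f)$ extends to an isometry
$\widehat V\colon\widehat\cE\to\cH$ intertwining the Hamiltonians and the spatial motions.

\emph{The observable.} Let $0<\delta\le R/2$, and let $f\in\cD(B(0,R+\delta))$ be radial and equal to $1$
on $B$. The function $y\mapsto\beta_y(f)$ is continuous, radial and non-negative. It is positive in $0$
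and vanishes for $|y|\ge\delta$. We can thus write $\eps\iota\,\beta_y(f)\,dy=c_\delta\,d\rho_\delta(y)$ with
$c_\delta>0$ and a smearing $\rho_\delta$. Put
\begin{gather*}
F=c_\delta^{-1}\big(e^{L(f)}\cos\Phi(f)-1\big),\qquad\rho'=\rho*\rho_\delta.
\end{gather*}
Let $X$ be $3R$-separated. The restrictions of $\Pi$ to the balls $B(x,\delta)$, $x\in X$, are independent,
and each has at most one point. Hence, for every choice of signs,
\begin{gather*}
e^{|X|L(f)}Z\Big(\sum_{x\in X}\pm f(\cdot-x)\Big)=\sum_{Y\subseteq X}c_\delta^{|Y|}S_{\rho'}(Y).
\end{gather*}
The average of the left hand side over the signs is $\int\prod_{x\in X}(1+c_\delta F_x)\,d\mu$. Induction on
$|X|$ now proves (b).

Finally, let $\rho=\delta_0$. The same computation with $V$ in place of $Z$ gives
$\widehat Vq(\prod_{x\in X}F_x)=\Psi_{\rho_\delta}(X)$ for $3R$-separated $X\subseteq\{x_0>2R\}$. The measure
$\mu$ does not depend on $\delta$, so we may let $\delta\to0$ and find that these $\Psi(X)$ lie in the range of
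$\widehat V$. For each $n$, the map $\Psi$ is real analytic on the connected manifold of $n$-point subsets of
$\R^d_+$, because its kernel is. Hence the range contains every $\Psi(X)$, and $\widehat V$ is unitary.
\end{proof}

\begin{Example}
Let $S^T$ denote the truncated Schwinger function. Suppose that
\begin{gather}\label{eq:cluster}
\sum_{y\in Y\subseteq X,\ |Y|=n}|S^T(Y)|\le C^n
\end{gather}
for all $1$-separated $X$, all $y\in X$ and all $n$. Then Lemma~\ref{lem:poly}, applied to
$\zeta(Y)=S^T(Y)\prod_{y\in Y}t_y$, shows that $S$ is positive at low density.

This covers every real Wick polynomial $\sum_{j=1}^r\lambda_j{:}\varphi^j{:}$ of the free field of mass $m>0$,
in every dimension. Here $S^T(Y)$ is a sum over connected graphs on $Y$ without self-contractions and with
degrees at most $r$. Such a graph is built from $y$ in at most $rn$ steps. Each step chooses a partner vertex
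for the first free leg, the degree of this vertex if it is new, and one of its legs. Since
$\sum_{x'\in X\setminus\{x\}}P_0(x-x')$ is uniformly bounded, each step contributes a bounded factor. This
proves \eqref{eq:cluster}.
\end{Example}

\begin{Remark}
The measure constructed in Theorem~\ref{thm:real} has the same moments as the noise with Fourier transform
$e^{-L}$, although $\widehat\cE$ can be the whole Wightman Hilbert space. In Theorems~\ref{thm:measure}
and~\ref{thm:main}, by contrast, the Schwinger functions are the moments of $\Phi$ itself.
\end{Remark}

\appendix
\section{Polymer estimates}

This appendix contains two non-vanishing results. They are variants of standard arguments for polymer
models \cite{GK71,KP86}, and we include the proofs.

\begin{Lemma}\label{lem:poly}
Let $\zeta$ be a complex function on the non-empty subsets of a finite set $\Lambda$, with
$\sum_{Y\ni y}2^{|Y|}|\zeta(Y)|\le1$ for all $y$. For $V\subseteq\Lambda$ let $\Xi(V)$ be the sum of
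$\prod\zeta(Y)$ over all families of disjoint non-empty subsets of $V$. Then $\Xi(\Lambda)\ne0$, and
$\Xi(\Lambda)>0$ if $\zeta$ is real.
\end{Lemma}

\begin{proof}
Since $\Xi(\varnothing)=1$, it suffices to show that
$|\Xi(V)-\Xi(V\setminus\{y\})|\le\frac12|\Xi(V\setminus\{y\})|$ for $y\in V$. The difference equals
$\sum_{y\in Y\subseteq V}\zeta(Y)\Xi(V\setminus Y)$, and
$|\Xi(V\setminus Y)|\le2^{|Y|-1}|\Xi(V\setminus\{y\})|$ by induction on $|V|$.
\end{proof}

\begin{Lemma}\label{lem:high}
For $z$ in a finite set $\Lambda$, let $\lambda_z$ be a complex measure of total mass one and $U_z\ge0$ a
function with $\int e^{U_z}d|\lambda_z|\le A$. For $\varnothing\ne X\subseteq\Lambda$, let $W_X$ be a measurable
function of the variables indexed by $X$. Suppose that
\begin{gather*}
|W_X|\le w_X\sum_{z\in X}U_z,\qquad\sum_{X\ni y}(24A^2)^{|X|}w_X\le1\quad\text{for all }y.
\end{gather*}
Then $\int\exp(\sum_XW_X)\,d\bigotimes_z\lambda_z\ne0$.
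\end{Lemma}

\begin{proof}
We call a family of sets connected if its intersection graph is connected. Expanding
$\prod_X(1+(e^{W_X}-1))$ shows that the integral equals $\Xi(\Lambda)$ for
\begin{gather*}
\zeta(Y)=\sum_\Gamma\int\prod_{X\in\Gamma}(e^{W_X}-1)\,d\bigotimes_{z\in Y}\lambda_z,
\end{gather*}
where $\Gamma$ runs over the connected families with union $Y$. Let $\E$ refer to the product of the
probability measures $|\lambda_z|/\|\lambda_z\|$. As $1\le\|\lambda_z\|\le A$, we have $\E e^{U_z}\le A$. Put
$w'_X=(2A)^{|X|}w_X$ and $w''_X=e^{|X|}w'_X$. Since $8e<24$, the hypothesis implies
$\sum_{X\ni y}|X|w''_X\le1/(2A)$. Using $t(e^x-1)\le e^{tx}-1$ for $t\ge1$, we get
\begin{gather}\label{eq:act}
\sum_{Y\ni y}2^{|Y|}|\zeta(Y)|
\le\sum_\Gamma\E\prod_{X\in\Gamma}\Big(\prod_{z\in X}e^{w'_XU_z}-1\Big),
\end{gather}
where $\Gamma$ now runs over the connected families covering $y$.

We expand each factor into products of the terms $e^{w'_XU_z}-1$ and collect the terms with the same $z$.
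Thus we call a pair $b=(z,\cB)$, where $\cB$ is a non-empty family of sets containing $z$, a \emph{bouquet}.
It has the support $\bar b=\bigcup\cB$ and the weight $u_b=\E\prod_{X\in\cB}(e^{w'_XU_z}-1)$. By independence,
the right hand side of \eqref{eq:act} is at most the sum of $\prod u_b$ over the connected families of
bouquets covering $y$. Singling out a member $X\ni y$ of $\cB$, we find
\begin{gather*}
\sum_{b\colon y\in\bar b}u_be^{|\bar b|}
\le\sum_{X\ni y}\sum_{z\in X}w''_X\,\E\Big(U_z\exp\Big(U_z\sum_{X'\ni z}w''_{X'}\Big)\Big)
\le\sum_{X\ni y}\sum_{z\in X}w''_X\,\E e^{U_z}\le\frac12.
\end{gather*}
Let $s_n$ be the maximum over $y$ of $1+\sum\prod u_b$, where we sum over the connected families of at most
$n$ bouquets covering $y$. If we remove from such a family the bouquets whose support contains $y$, then each
remaining component meets one of them, and distinct components have disjoint supports. Hence $s_n\le e$ implies
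\begin{gather*}
s_{n+1}\le\max_y\prod_{b\colon y\in\bar b}\big(1+u_bs_n^{|\bar b|}\big)\le e^{1/2}.
\end{gather*}
As $s_0=1$, the sum \eqref{eq:act} is at most $e^{1/2}-1<1$, and Lemma~\ref{lem:poly} applies.
\end{proof}

\end{document}
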